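# Sets of integers with asymptotically maximal Wiener norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ we construct a set $A$ of $n$ integers with $\|\widehat{1_A}\|_1\ge(1-O((\log n)^{-c}))\sqrt n$, where $c>0$ is absolute. This replaces Sanders' constant $0.953\ldots$ by the optimal constant $1$ and answers a question of Bourgain. We also find the asymptotically largest Wiener norm of a subset of an interval at every fixed density, and we construct a rank-one probability-preserving transformation with simple Lebesgue spectrum. All three results follow from one theorem on lifting functions from finite abelian groups to the integers.

## 1. Introduction

Write $\mathbb T=\mathbb R/\mathbb Z$, $e(t)=\exp(2\pi it)$, $[N]=\{0,\dots,N-1\}$ and $\widehat f(\xi)=\sum_x f(x)e(-x\xi)$. Put
$$\beta_n=\sup\big\{n^{-1/2}\|\widehat{1_A}\|_{L^1(\mathbb T)}:\ A\subset\mathbb Z,\ |A|=n\big\}.$$
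Parseval's identity gives $\beta_n\le1$. Bourgain [3] proved that $\beta_n\le 1-c(\log n)/n$ and asked whether $\sup_{n>1}\beta_n<1$. Equivalently, he asked whether $c_{\rm B}:=1-\limsup\beta_n$ is positive.

### Previous results

Aistleitner [1] proved $\limsup\beta_n\ge\sqrt\pi/2=0.886\ldots$. The best bound I know of is due to Sanders [13], who obtained
$$\limsup\beta_n\ge0.953\ldots$$
by lifting Ruzsa's Sidon sets from $\mathbb Z/p(p-1)\mathbb Z$ to an interval. A preprint of el Abdalaoui [7] claims the value $1$ for lifts of Singer sets, but Sanders [13, §5] proves that such lifts stay a constant factor below $\sqrt n$.

For coefficients $\pm1$, OpenAI [10, 11] recently constructed flat, and even ultraflat, polynomials. The set of positions of the coefficient $+1$ in such a polynomial gives only the constant $1/\sqrt2$ in Bourgain's problem.

### New results

**Theorem 1.** *There is an absolute constant $c>0$ such that $\beta_n\ge1-O((\log n)^{-c})$ for all $n\ge2$. In particular $\beta_n\to1$ and $c_{\rm B}=0$.*

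This follows from a sharp result at every density.

**Theorem 2.** *There is an absolute constant $c>0$ such that, for all $N\ge2$ and $0\le n\le N$, some $A\subset[N]$ with $|A|=n$ satisfies*
$$\Big\|\,\big|\widehat{1_A}-\tfrac nN\widehat{1_{[N]}}\big|-\sqrt{n(1-n/N)}\,\Big\|_2\ll\frac{\sqrt N}{(\log N)^{c}}.$$
*Consequently*
$$\max_{A\subset[N],\,|A|=n}\|\widehat{1_A}\|_1=\sqrt{n(1-n/N)}+O\Big(\frac{\sqrt N}{(\log N)^{c}}\Big).$$

Bourgain's question arose in the spectral theory of rank-one transformations. Klemes and Reinhold [8] conjectured that these all have singular spectrum. Our method disproves this.

**Theorem 3.** *There is a rank-one measure-preserving transformation of a probability space with simple Lebesgue spectrum on the orthogonal complement of the constants.*

A diffeomorphism of $\mathbb T^3$ with simple Lebesgue spectrum was constructed in [12]. The new point in Theorem 3 is the rank-one property.

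The main tool is the following lifting theorem. For $f:[N]\to\mathbb C$ let $\mathcal F_Nf=N^{-1/2}\widehat f$, so that $\|\mathcal F_Nf\|_2^2=N^{-1}\sum_x|f(x)|^2$.

**Theorem 4.** *There is an absolute constant $C$ with the following property. Let $0<\varepsilon\le1/2$ and let $G$ be a finite abelian group. Suppose the nontrivial characters $\gamma$ of $G$ carry weights $w_\gamma\ge\varepsilon$ with $w_{\bar\gamma}=w_\gamma$ and $\sum_{\gamma\ne1} w_\gamma=1$. Then for every $N\ge\exp(\varepsilon^{-C})$ there are a map $\Pi:[N]\to G$ and pairwise disjoint measurable sets $E_\gamma\subset\mathbb T$ such that*
$$\big\|\,|\mathcal F_N(\gamma\circ\Pi)|-w_\gamma^{-1/2}1_{E_\gamma}\big\|_2\le\varepsilon\qquad\text{for all }\gamma\neq1 .$$

Thus each Fourier coefficient of a function on $G$ is spread evenly over its own part of the circle. In the lifts studied in [13], neighbouring coefficients interfere through the Dirichlet kernel, which causes the loss there.

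### Method and credit

The outline of the proof of Theorem 4 follows OpenAI [10]. One takes a function on an auxiliary torus with pairwise non-parallel frequencies, samples it along quadratic phases on many blocks, and makes the resulting spectra disjoint. The use of vectors orthogonal to exactly one frequency, to tune amplitudes separately, also appears there.

The three main components are different here. Our auxiliary function takes values in an arbitrary finite abelian group. Amplitudes are tuned by Gauss sums. The Pippenger–Spencer packing of [10] is replaced by an arithmetic packing, which gives quantitative bounds.

That packing rests on a Rokhlin-type lemma (compare [2]), proved with the min-hash device [4]. Prescribing the colours of linear forms is modelled on Wilson's method [14]. Section 6 uses Dillon's spread construction [6]. No theorem from [10–13] is used.

## 2. Notation and two lemmas

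All implied constants are absolute. We write $\mathbb Z_M=\mathbb Z/M\mathbb Z$, and $\|\xi\|$ for the distance from $\xi$ to $\mathbb Z$. The measure of $E\subset\mathbb T$ is $|E|$.

For $f,h\in L^2(\mathbb T)$ with $h\ge0$, put
$$\Delta(f,h)=\big\||f|-h\big\|_2 .$$
This is $1$-Lipschitz in each argument. If $h_j\ge0$ have pairwise disjoint supports and $c_j\in\mathbb C$, then pointwise
$$\Big|\,\big|\sum_j c_jf_j\big|-\sum_j|c_j|h_j\Big|\le\sum_j|c_j|\,\big||f_j|-h_j\big|.\tag{1}$$
This is the triangle inequality, since at each point at most one $h_j$ is nonzero.

**Lemma 5.** *Let $L,T$ be positive integers with $L$ odd, let $\gcd(b,L)=1$, and let $0<\rho\le1$. Put*
$$f(x)=e\Big(\Big(\frac bL+\frac{\rho}{2LT}\Big)x^2\Big),\qquad I=\{\xi\in\mathbb T: L\xi\in[0,\rho)\bmod1\}.$$
*Then $|I|=\rho$ and $\Delta(\mathcal F_Tf,\rho^{-1/2}1_I)\ll L(\rho T)^{-1/8}$.*

*Proof.* Let $\lambda=\rho/L$ and $Y=\sqrt{\lambda T}$. For $\xi\in[0,1)$ put
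$$Q(\xi)=T^{-1/2}\sum_{x\in[T]}e\Big(\frac{\lambda x^2}{2T}-x\xi\Big),\qquad U(\xi)=\lambda^{-1/2}e\Big(\frac18-\frac{T\xi^2}{2\lambda}\Big)1_{[0,\lambda)}(\xi).$$
Both functions have $L^2$ norm $1$. Completing the square and substituting $u=\sqrt{T/\lambda}\,(\xi-\lambda x/T)$ gives
$$\langle Q,U\rangle=\frac{e(-1/8)}T\sum_{x\in[T]}\int_{-Yx/T}^{Y(1-x/T)}e(u^2/2)\,du.$$
The Fresnel integral satisfies $\int_0^Ve(u^2/2)\,du=\frac12e(1/8)+O((1+V)^{-1})$ for $V\ge0$. Hence
$$|\langle Q,U\rangle-1|\ll\frac1T\sum_{x=0}^T\frac1{1+Yx/T}\ll\frac1T+Y^{-1/2}\ll Y^{-1/2},$$
and so $\|Q-U\|_2\ll(\lambda T)^{-1/8}$.

Quadratic Gauss sums to an odd modulus give $e(bx^2/L)=L^{-1/2}\sum_{k\in[L]}\omega_ke(kx/L)$ with $|\omega_k|=1$. Therefore
$$\mathcal F_Tf(\xi)=L^{-1/2}\sum_{k\in[L]}\omega_kQ(\xi-k/L).$$
The arcs $k/L+[0,\lambda)$ partition $I$. By (1), $\Delta(\mathcal F_Tf,\rho^{-1/2}1_I)\ll L^{1/2}(\lambda T)^{-1/8}$, which suffices. ∎

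The next lemma gives a colouring of the circle in which multiplication by given integers usually shifts the colour by prescribed amounts.

**Lemma 6.** *There is an absolute constant $C_0$ with the following property. Let $M$ be a positive even integer, $0<\eta<1$ and $B\ge2$. Let $m_1,\dots,m_d$ be nonzero integers whose absolute values are at most $B$ and multiplicatively independent. Let $\kappa_1,\dots,\kappa_d\in\mathbb Z_M$.*

*Then for every prime $P> MB^{C_0d^2/\eta}$ there are a map $\kappa:\mathbb T\to\mathbb Z_M$ and a set $V\subset\mathbb Z_P$ with $|V|\ge(1-\eta)P/M$ such that*
$$\kappa\Big(\frac{m_jt+z}P\Big)=\kappa_j,\qquad\kappa\Big(-\frac{m_jt+z}P\Big)=\kappa_j+\frac M2$$
*for all $j$, all $t\in V$, and all real $z$ with $|z|\le B$.*

*Proof.* By independence, there is a homomorphism $\chi$ from the multiplicative group $\langle-1,m_1,\dots,m_d\rangle$ to $\mathbb Z_M$ with $\chi(-1)=M/2$ and $\chi(m_j)=\kappa_j$.

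Put $k=\lceil8d/\eta\rceil$. Let $F^-$, $F$ and $F^+$ be the sets of integers $\pm\prod_j m_j^{e_j}$ with all exponents in $[1,k-1]$, $[0,k-1]$ and $[0,k]$ respectively. Then
$$F^-\subset\mu F\subset F^+\quad\text{for }\mu\in\{1,\pm m_1,\dots,\pm m_d\},\tag{2}$$
and $|F^-|/|F^+|=\big(\frac{k-1}{k+1}\big)^d\ge1-\eta/4$.

Divide $\mathbb T$ into the arcs $[i/Z,(i+1)/Z)$, where $Z=\lceil4|F^+|^2/\eta\rceil$, and order these arcs uniformly at random. Call $\xi$ *good* if both of the following hold:

- the points $\lambda\xi$, for $\lambda\in F^+$, lie in different arcs;
- the $\lambda\in F^+$ whose arc comes first belongs to $F^-$.

The first condition fails on a set of measure at most $\binom{|F^+|}2\frac2Z\le\eta/4$. When it holds, the first $\lambda$ is uniformly distributed in $F^+$. We can therefore fix an order for which the good set has measure at least $1-\eta/2$.

For any $\xi$, let $\lambda(\xi)$ be the element $\lambda\in F$ for which the arc containing $\lambda\xi$ comes first. In case of a tie, take the least such $\lambda$. Define $\kappa(\xi)=\kappa_0-\chi(\lambda(\xi))$. Choose the constant $\kappa_0$ so that the set $\mathcal G$ of good points with $\kappa(\xi)=0$ has measure at least $(1-\eta/2)/M$.

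If $\xi$ is good and $\mu=\pm m_j$, then (2) gives $\lambda(\mu\xi)=\lambda(\xi)/\mu$. Thus
$$\kappa(\pm m_j\xi)=\chi(\pm m_j)\qquad(\xi\in\mathcal G).\tag{3}$$

Put $Q=Z\prod_j|m_j|^k$. Since $\lambda Z$ divides $Q$ for every $\lambda\in F^+$, both $\kappa$ and $1_{\mathcal G}$ are constant on each arc $(i/Q,(i+1)/Q)$. In particular $t/P\in\mathcal G$ for at least $P|\mathcal G|-Q$ residues $t$.

From these residues, discard every $t$ for which some $m_jt/P$ is within $B/P$ of $Q^{-1}\mathbb Z$. Since $P\nmid m_j$, this removes at most $3dBQ$ residues. Let $V$ consist of those that remain. The required identities follow from (3), and
$$|V|\ge(1-\eta/2)P/M-4dBQ.$$
Finally, $8dBQ/\eta\le B^{C_0d^2/\eta}$ for a suitable absolute $C_0\ge 1$. Hence $|V|\ge(1-\eta)P/M$. ∎

## 3. Flat exponentials with disjoint spectra

**Proposition 7.** *There is an absolute constant $C_1$ with the following property. Let $a_1,\dots,a_K\in\mathbb Z^D$ be nonzero and pairwise non-parallel. Let $W_1,\dots,W_K>0$ have sum $1/2$. Suppose that $R\geq 2$ is an upper bound for $K$, $D$, every $\|a_i\|_\infty$ and every $1/W_i$.*

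*Then for every $N\ge\exp(R^{C_1})$ there are a map $\phi:[N]\to\mathbb T^D$ and measurable sets $E_1,\dots,E_K\subset\mathbb T$ such that the $2K$ sets $\pm E_i$ are pairwise disjoint and*
$$\Delta\big(\mathcal F_Ne(a_i\cdot\phi),\,W_i^{-1/2}1_{E_i}\big)\le1/R\qquad(1\le i\le K).$$

*Proof.* After increasing $C_1$, we may assume that $R$ exceeds any given absolute constant.

**Step 1: separating vectors.** The $K^2$ vectors $a_j$ and $|a_i|^2a_j-(a_i\cdot a_j)a_i$, for $i\ne j$, are nonzero. Each is orthogonal to at most a proportion $1/(K^2+1)$ of $\{0,\dots,K^2\}^D$. Choose $u_0$ in this box orthogonal to none of them, and put $u_i=|a_i|^2u_0-(a_i\cdot u_0)a_i$. Then
$$a_j\cdot u_i=0\iff i=j\qquad(0\le i\le K,\ 1\le j\le K),\tag{4}$$
and $H:=\max_{i,j}|a_j\cdot u_i|\le R^{O(1)}$.

The conclusion is unchanged if $(a_i,E_i)$ is replaced by $(-a_i,-E_i)$. We may therefore assume that $n_i:=a_i\cdot u_0>0$.

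**Step 2: parameters.** Put
$$\ell_i=\lceil R^3W_i\rceil,\qquad M=2\sum_i\ell_i\in[R^3,R^3+2R].$$
Choose a prime $S$ with $\max(H,R^2M)<S\le R^{O(1)}$. Choose distinct primes $p_1,\dots,p_K$ with
$$\frac{2^Rn_i}{W_i}\le p_i\le(1+R^{-2})\frac{2^Rn_i}{W_i}.\tag{5}$$
These exist by the prime number theorem with error term $O(Y/\log^4Y)$. Indeed, for $Y\ge2^R$ the interval $[Y,(1+R^{-2})Y]$ contains $\gg Y/\log^3Y$ primes, hence more than $K$. Each $p_i$ exceeds $S$. Set
$$L=\prod_ip_i\le\exp(R^{O(1)}),\qquad L_i=L/p_i.$$

For $s\in[S]$, let $r_{i,s}\in[S]$ be the residue of $L_in_is$ modulo $S$. Since $S\nmid L_in_i$, the map $s\mapsto r_{i,s}$ is a permutation. Hence the set
$$\mathcal S=\{s\in[S]:r_{i,s}+\ell_i\le S\text{ for all }i\}$$
has at least $S-M\ge(1-R^{-2})S$ elements. For $s\in\mathcal S$ define
$$\kappa_{i,s}=\ell_1+\dots+\ell_{i-1}+(r_{i,s}\bmod\ell_i)\in[M/2],$$
using the least nonnegative residue. The integer $\kappa_{i,s}$ determines both $i$ and $r_{i,s}\bmod\ell_i$.

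**Step 3: independent multipliers.** Choose distinct primes $q_{i,s}$, for $1\le i\le K$ and $s\in\mathcal S$, with $H<q_{i,s}\le R^{O(1)}$. By the Chinese remainder theorem there are $v_s\in\mathbb Z^D$, with coordinates of size at most $\exp(R^{O(1)})$, such that for every $i$
$$v_s\equiv u_i\pmod{q_{i,s}},\qquad v_s\equiv u_0\pmod{q_{i,s'}}\quad(s'\ne s).$$
Put $m_{i,s}=a_i\cdot v_s$. By (4), $q_{i',s'}$ divides $m_{i,s}$ exactly when $(i',s')=(i,s)$. So the $m_{i,s}$ are nonzero and their absolute values are multiplicatively independent.

Apply Lemma 6 to the integers $m_{i,s}$ and the colours $\kappa_{i,s}$, with
$$\eta=R^{-2},\qquad B=\max\big(2LH,\ \max_{i,s}|m_{i,s}|\big).$$
We obtain a prime $P$ with $B<P\le\exp(R^{O(1)})$, a colouring $\kappa$ and a set $V$.

At least $(1-R^{-2})^2SP/M$ pairs $(s,t)\in\mathcal S\times[P]$ satisfy $Lt\bmod P\in V$. Choose a set $\Omega$ of such pairs of size
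$$J=\lceil(1-R^{-2})^2SP/M\rceil=(1+O(R^{-2}))\,SP/R^3.$$
For $(s,t)\in\Omega$ define
$$\theta_{s,t}=\frac tPv_s+\frac s{SP}u_0,\qquad\rho_i=\frac{R^32^Rn_i}{SPp_i},$$
$$I_{i,s,t}=\{\xi\in\mathbb T:\ L_i(\xi-a_i\cdot\theta_{s,t})\in[0,\rho_i)\bmod1\}.$$
By (5),
$$\rho_i\le\frac{\ell_i}{SP},\qquad J\rho_i=(1+O(R^{-2}))W_i.\tag{6}$$

**Step 4: the $2KJ$ sets $\pm I_{i,s,t}$ are pairwise disjoint.** Let $\zeta=\sigma\xi$ with $\sigma=\pm1$ and $\xi\in I_{i,s,t}$. We show that $\zeta$ determines $\sigma$, $i$, $s$ and $t$. By (6), there is a real $z\in[0,\ell_i)$ with
$$L_i\xi\equiv\frac{L_im_{i,s}t}P+\frac{L_in_is+z}{SP}\pmod1.\tag{7}$$

First multiply (7) by $p_i$. This gives $L\xi\equiv(m_{i,s}Lt+z')/P$ with $0\le z'\le LH+L\le B$. By Lemma 6, $\kappa(L\zeta)$ equals $\kappa_{i,s}$ if $\sigma=1$, and $\kappa_{i,s}+M/2$ if $\sigma=-1$. So $\zeta$ determines $\sigma$, and hence $\xi$. It also determines $i$ and $r_{i,s}\bmod\ell_i$.

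Next multiply (7) by $P$. This gives $PL_i\xi\equiv(r_{i,s}+z)/S\pmod 1$. Since $s\in\mathcal S$, the real number $r_{i,s}+z$ lies in $[0,S)$, so it is determined. We already know $r_{i,s}\bmod\ell_i$, and $0\le z<\ell_i$. Therefore $r_{i,s}$ and $z$ are determined, and so is $s$.

Now (7) determines $L_im_{i,s}t$ modulo $P$. Since $P\nmid L_im_{i,s}$, it determines $t$.

Put $E_i=\bigcup_{(s,t)\in\Omega}I_{i,s,t}$. We have shown that the sets $\pm E_i$ are pairwise disjoint and that $|E_i|=J\rho_i$.

**Step 5: the map $\phi$.** Let $T=\lfloor N/J\rfloor$ and
$$\alpha=\sum_{j=1}^K\frac{u_j}{p_j}+\frac{R^32^R}{2TLSP}\,u_0\in\mathbb R^D.$$
By (4), and because every $p_j$ exceeds $H$,
$$a_i\cdot\alpha=\frac{b_i}{L_i}+\frac{\rho_i}{2L_iT}\qquad\text{with }\gcd(b_i,L_i)=1.$$
Thus Lemma 5 applies to $f_i(x)=e((a_i\cdot\alpha) x^2)$.

List the vectors $\theta_{s,t}$, for $(s,t)\in\Omega$, as $\theta_0,\dots,\theta_{J-1}$. Define
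$$\phi(jT+x)=x^2\alpha+x\theta_j\qquad(j\in[J],\ x\in[T]).$$
Fewer than $J$ points of $[N]$ remain, and on these we put $\phi=0$. Up to an error of $L^2$ norm at most $\sqrt{J/N}$, the function $\mathcal F_Ne(a_i\cdot\phi)$ equals
$$\xi\longmapsto\sqrt{T/N}\sum_{j\in[J]}e(-jT\xi)\,\mathcal F_Tf_i(\xi-a_i\cdot\theta_j).$$
Lemma 5, Step 4 and (1) give
$$\Delta\Big(\mathcal F_Ne(a_i\cdot\phi),\sqrt{\tfrac T{N\rho_i}}\,1_{E_i}\Big)\ll JL(\rho_iT)^{-1/8}+\sqrt{J/N}.$$
The quantities $J$, $L$ and $1/\rho_i$ are at most $\exp(R^{O(1)})$ and do not depend on $N$. So the right side is at most $R^{-2}$ if $C_1$ is large enough. Finally, (6) gives
$$\Big\|\Big(\sqrt{\tfrac T{N\rho_i}}-W_i^{-1/2}\Big)1_{E_i}\Big\|_2=\Big|\sqrt{JT/N}-\sqrt{J\rho_i/W_i}\Big|\ll R^{-2}.$$
The total error is $O(R^{-2})$, which is at most $1/R$ for large $R$. ∎

## 4. Proof of the lifting theorem

To use Proposition 7, we model $G$ on a torus so that almost all Fourier mass lies on primitive vectors, meaning vectors whose coordinates have greatest common divisor $1$.

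**Lemma 8.** *Let $G$ be a nontrivial finite abelian group and let $0<\eta\le1/|G|$. There are $D\ll\log(1/\eta)$, a measurable map $\psi:\mathbb T^D\to G$, and finite sets $\Lambda_\gamma\subset\mathbb Z^D$ indexed by the nontrivial characters, with the following properties. Write $c_\gamma(a)$ for the Fourier coefficients of $\gamma\circ\psi$.*

1. *The sets $\Lambda_\gamma$ are pairwise disjoint, consist of primitive vectors, and satisfy $\Lambda_{\bar\gamma}=-\Lambda_\gamma$.*
2. *We have $\sum_{a\notin\Lambda_\gamma}|c_\gamma(a)|^2\le\eta^2$.*
3. *We have $|\Lambda_\gamma|\le\eta^{-O(1)}$. For $a\in\Lambda_\gamma$, both $\|a\|_\infty$ and $1/|c_\gamma(a)|$ are at most $\eta^{-O(1)}$.*

*Proof.* Write $G=\prod_{i=1}^r\mathbb Z_{q_i}$ with $r\le\log_2|G|$. Let $m$ be the least integer with $(3/5)^m\le\eta^3/2$, and let $D=r+m$. For elements $g_1,\dots,g_m\in G$ to be chosen, define
$$\psi(y)=\big(\lfloor q_iy_i\rfloor\big)_{i\le r}+\sum_{j=1}^m\lfloor2y_{r+j}\rfloor g_j\qquad(y\in[0,1)^D).$$
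If $\gamma(x)=e(\sum_i b_ix_i/q_i)$, then $\gamma\circ\psi$ is a product of unimodular functions of one variable each. These are of two kinds.

- The $k$th Fourier coefficient of $e(b_i\lfloor q_iy\rfloor/q_i)$ vanishes unless $k\equiv b_i\pmod{q_i}$. Its modulus is at most $\min(1,q_i/(\pi|k|))$.
- The $k$th Fourier coefficient of $\gamma(g_j)^{\lfloor2y\rfloor}$ has modulus $|1-\gamma(g_j)|/(\pi|k|)$ for odd $k$. It vanishes for even $k\ne0$.

The congruences show that the functions $c_\gamma$ have pairwise disjoint supports. For each factor, the $3/2$-th powers of the moduli of its coefficients sum to at most $4$. Hence
$$\sum_a|c_\gamma(a)|^{3/2}\le4^D,\qquad\text{and also}\qquad|c_\gamma(a)|\le\frac{|G|}{\|a\|_\infty}\quad(a\ne0).\tag{8}$$

Call $a$ *bad* if none of its last $m$ coordinates is $\pm1$. Applying Parseval's identity to each factor gives
$$\sum_{a\text{ bad}}|c_\gamma(a)|^2=\prod_{j=1}^m\Big(1-\frac{2|1-\gamma(g_j)|^2}{\pi^2}\Big).$$
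For $\gamma\ne1$ and independent uniform $g_j$, the expectation of this product is $(1-4/\pi^2)^m\le(3/5)^m$. Summing over $\gamma$, we can fix the $g_j$ so that the product is at most $|G|\eta^3/2\le\eta^2/2$ for every $\gamma\ne1$.

Put $\tau=(4^{-D}\eta^2/2)^2$, so that $1/\tau\le\eta^{-O(1)}$. Let $\Lambda_\gamma$ be the set of $a$ that are not bad and satisfy $|c_\gamma(a)|\ge\tau$. These vectors are primitive, and $c_{\bar\gamma}(-a)=\overline{c_\gamma(a)}$. This proves property 1.

By (8), the coefficients of modulus less than $\tau$ have total square mass at most $\tau^{1/2}4^D=\eta^2/2$. This proves property 2. Finally, $|\Lambda_\gamma|\le\tau^{-2}$, and $\|a\|_\infty\le|G|/\tau$ on $\Lambda_\gamma$. This proves property 3. ∎

**Proof of Theorem 4.** The hypotheses imply $2\le|G|\le2/\varepsilon$. Apply Lemma 8 with $\eta=\varepsilon^2/10$. Put $\Lambda=\bigcup_\gamma\Lambda_\gamma$ and
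$$\sigma_\gamma^2=\sum_{a\in\Lambda_\gamma}|c_\gamma(a)|^2\in[1-\eta^2,1],\qquad W_a=\frac{w_\gamma|c_\gamma(a)|^2}{\sigma_\gamma^2}\quad(a\in\Lambda_\gamma).$$
Then $W_{-a}=W_a$ and $\sum_{a\in\Lambda}W_a=1$.

Choose one vector from each pair $\pm a$ in $\Lambda$. The chosen vectors are pairwise non-parallel, because they are primitive. By property 3, Proposition 7 applies to them with some $R$ satisfying $|\Lambda|/\eta\le R\le\varepsilon^{-O(1)}$, provided $C$ is large enough.

Set $E_{-a}=-E_a$. We then have a map $\phi$ and pairwise disjoint sets $E_a$ with
$$\Delta\big(\mathcal F_Ne(a\cdot\phi),W_a^{-1/2}1_{E_a}\big)\le\eta/|\Lambda|\qquad(a\in\Lambda).$$

Let $E_\gamma=\bigcup_{a\in\Lambda_\gamma}E_a$. Write $\gamma\circ\psi=F_\gamma+r_\gamma$, where $F_\gamma(y)=\sum_{a\in\Lambda_\gamma}c_\gamma(a)e(a\cdot y)$. For $a\in\Lambda_\gamma$ we have $|c_\gamma(a)|W_a^{-1/2}=\sigma_\gamma w_\gamma^{-1/2}$. So (1) gives, for every $y\in\mathbb T^D$,
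$$\Delta\big(\mathcal F_N(F_\gamma(\phi+y)),\ \sigma_\gamma w_\gamma^{-1/2}1_{E_\gamma}\big)\le\eta.$$
For the remainders, translation invariance gives
$$\int_{\mathbb T^D}\sum_{\gamma\ne1}\frac1N\sum_{x\in[N]}|r_\gamma(\phi(x)+y)|^2\,dy=\sum_{\gamma\ne1}\|r_\gamma\|_2^2\le|G|\eta^2.$$
Fix $y$ for which the integrand is at most $|G|\eta^2$, and define $\Pi(x)=\psi(\phi(x)+y)$. Then
$$\Delta\big(\mathcal F_N(\gamma\circ\Pi),w_\gamma^{-1/2}1_{E_\gamma}\big)\le\eta+|G|^{1/2}\eta+\eta^2\varepsilon^{-1/2}\le\varepsilon.\qquad∎$$

The sets in Theorem 4 almost cover the circle. Since $\|\mathcal F_N(\gamma\circ\Pi)\|_2=1$, we have $|E_\gamma|\ge(1-\varepsilon)^2w_\gamma$. Thus $E=\bigcup_\gamma E_\gamma$ satisfies
$$|\mathbb T\setminus E|\le2\varepsilon.\tag{9}$$

## 5. The Wiener norm

**Proof of Theorem 2.** We may assume that $N$ is large. Put $\varepsilon=(\log N)^{-1/C}$, with $C$ as in Theorem 4. Choose a prime $q\in[\frac12\varepsilon^{-1/4},\varepsilon^{-1/4}]$. Choose $1\le k\le q-1$ so that $\delta=k/q$ satisfies $|\delta-n/N|\le1/q$.

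Let $B=\{0,\dots,k-1\}\subset\mathbb Z_q$ and write $1_B-\delta=\sum_{\gamma\ne1}c_\gamma\gamma$. For $\gamma(x)=e(bx/q)$ we have
$$|c_\gamma|=\frac{|\sin(\pi bk/q)|}{q\,|\sin(\pi b/q)|}\ge q^{-2}.$$
Also $\sum_\gamma|c_\gamma|^2=v^2$, where $v=\sqrt{\delta(1-\delta)}$. The weights $w_\gamma=|c_\gamma|^2/v^2$ are therefore symmetric, have sum $1$, and are at least $q^{-4}\ge\varepsilon$.

Let $\Pi$ be given by Theorem 4 for these weights. Put $A'=\Pi^{-1}(B)$ and
$$f=1_{A'}-\delta1_{[N]}=\sum_{\gamma\ne1}c_\gamma\,(\gamma\circ\Pi).$$
Since $|c_\gamma|w_\gamma^{-1/2}=v$ for every $\gamma$, (1) and (9) give
$$\Delta(\mathcal F_Nf,v)\le q\varepsilon+\sqrt{2\varepsilon}\ll1/q.$$

We next correct the cardinality. Parseval's identity and the classical bound $\|\widehat{1_{[N]}}\|_1\ll\log N$ give
$$\Big|\frac{|A'|}N-\delta\Big|=|\langle\mathcal F_Nf,\mathcal F_N1\rangle|\le\Delta(\mathcal F_Nf,v)+v\|\mathcal F_N1\|_1\ll1/q.$$
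So adding or deleting $O(N/q)$ points turns $A'$ into a set $A\subset[N]$ of size $n$. Moreover
$$\big\|\mathcal F_N(1_A-\tfrac nN)-\mathcal F_Nf\big\|_2\ll q^{-1/2},\qquad\Big|v-\sqrt{\tfrac nN(1-\tfrac nN)}\Big|\le q^{-1/2}.$$
This proves the first assertion, with $c=1/(8C)$.

For any $A\subset[N]$ of size $n$, the $L^1$ norms of $\widehat{1_A}$ and $\widehat{1_A}-\frac nN\widehat{1_{[N]}}$ differ by $O(\log N)$. The latter function has $L^2$ norm $\sqrt{n(1-n/N)}$. This gives the upper bound in the second assertion, and the first assertion gives the lower bound. ∎

**Proof of Theorem 1.** We may assume that $n$ is large. With $c$ as in Theorem 2, take $N=\lceil n(\log n)^c\rceil$. Then
$$\beta_n\ge\sqrt{1-n/N}-O\big(\sqrt{N/n}\,(\log N)^{-c}\big)\ge1-O\big((\log n)^{-c/2}\big).\qquad∎$$

## 6. A rank-one transformation with Lebesgue spectrum

To obtain a finite invariant measure, we need flat sets that are close to arithmetic progressions. The next lemma supplies them.

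**Lemma 9.** *For each $0<\delta\le1/2$ there is an integer $q$ with the following property. For all sufficiently large $N$ there are a map $s:[N]\to\{0,\dots,q\}$ and a function $\Phi\ge0$ on $\mathbb T$, with $\int\Phi\le\delta$, such that*
$$\bigg|\frac1N\Big|\sum_{x\in[N]}e(-x\zeta-s(x)\eta)\Big|^2-1\bigg|\le\Phi(\zeta)\qquad\text{whenever }\zeta,\eta\in\mathbb T\text{ and }\|\eta\|\ge\delta.$$

*Proof.* Let $q$ be prime and let $G=\mathbb Z_q^2$. List the lines through the origin as $\ell_0,\dots,\ell_q$. Define $s_0(g)=j$ for $g\in\ell_j\setminus\{0\}$, and $s_0(0)=0$. Then
$$e(-\eta s_0)=\sum_{j=0}^qe(-j\eta)1_{\ell_j}+(1-\Sigma)1_{\{0\}},\qquad\text{where }\Sigma=\sum_{j=0}^qe(-j\eta).$$
If $\|\eta\|\ge\delta$, then $|\Sigma|\le1/\delta$.

Expand $e(-\eta s_0)=\sum_\gamma c_\gamma(\eta)\gamma$, so that $|c_\gamma(\eta)|\le1$. Each nontrivial character is trivial on exactly one of the lines. Hence, uniformly for $\|\eta\|\ge\delta$,
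$$|c_1(\eta)|\ll\frac1{q\delta},\qquad\sqrt{q^2-1}\,|c_\gamma(\eta)|=1+O\Big(\frac1{q\delta}\Big)\quad(\gamma\ne1).$$

Apply Theorem 4 with $w_\gamma=1/(q^2-1)$ and $\varepsilon\le q^{-2}$, and put $s=s_0\circ\Pi$. By (1), for every $\eta$ with $\|\eta\|\ge\delta$ we have the pointwise bound $\big||\mathcal F_Ne(-\eta s)|-1\big|\le\Psi$, where
$$\Psi=\frac{C_2}{q\delta}\big(1+|\mathcal F_N1|\big)+1_{\mathbb T\setminus E}+\sum_{\gamma\ne1}\Big||\mathcal F_N(\gamma\circ\Pi)|-w_\gamma^{-1/2}1_{E_\gamma}\Big|$$
and $C_2$ is absolute. The function $\Psi$ does not depend on $\eta$. By (9),
$$\|\Psi\|_2\le\frac{2C_2}{q\delta}+\sqrt{2\varepsilon}+q^2\varepsilon.$$
Choose $q$ large and then $\varepsilon$ small, so that $\|\Psi\|_2\le\delta/3$. Then $\Phi=2\Psi+\Psi^2$ has the required properties. ∎

We recall the rank-one construction. Its data are heights $h_k$ and sets $A_k\subset\{0,\dots,h_{k+1}-h_k\}$. Each $A_k$ contains $0$, has at least two elements, and has all gaps at least $h_k$. The $k$th tower has $h_k$ levels and is cut into $|A_k|$ equal columns. These are placed in the next tower with their bases at the levels in $A_k$, and the other levels are filled with spacers.

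We use the following standard facts [3, 5, 8, 9].

- The total measure is finite if $\prod_kh_{k+1}/(|A_k|h_k)<\infty$. The resulting transformation is then ergodic and has simple spectrum.
- Put $P_k=|A_k|^{-1/2}\widehat{1_{A_k}}$ and $R_{j,k}=\prod_{j\le i<k}|P_i|^2$. The spectral measure $\sigma_j$ of the normalised indicator of the base of the $j$th tower is the weak limit of $R_{j,k}\,d\xi$ as $k\to\infty$.
- The maximal spectral type is that of $\sum_j2^{-j}\sigma_j$.

**Proof of Theorem 3.** For $k\ge1$, let $q_k$ be given by Lemma 9 with $\delta=2^{-k}$. Start with $h_1=2q_1$. Given $h_k\ge2^kq_k$, put $g_k=h_k+q_k$. Choose $N_k\ge2$ so large that Lemma 9 supplies $s_k$ and $\Phi_k$, and so that
$$h_{k+1}:=g_kN_k\ge2^{k+1}q_{k+1}.$$
Define
$$A_k=\{g_kx+s_k(x)-s_k(0):x\in[N_k]\}.$$
Its gaps are at least $h_k$, its least element is $0$, and its greatest is at most $h_{k+1}-h_k$. Moreover
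$$\frac{h_{k+1}}{|A_k|h_k}=1+\frac{q_k}{h_k}\le1+2^{-k}.$$
So the total measure is finite, and we normalise it to be $1$.

Taking $\zeta=g_k\xi$ and $\eta=\xi$ in Lemma 9 gives
$$\big||P_k(\xi)|^2-1\big|\le\Phi_k(g_k\xi)\qquad(\|\xi\|\ge2^{-k}).\tag{10}$$
Since $\sum_k\int\Phi_k<\infty$, the series $\sum_k\big||P_k(\xi)|^2-1\big|$ converges for almost every $\xi$. Each $P_k$ has finitely many zeros. Hence $R_{j,k}$ converges almost everywhere, as $k\to\infty$, to a finite and strictly positive function $R_j$.

The sum $A_j+\dots+A_{k-1}$ is direct and lies in $[h_k]$. So $R_{j,k}$ is a trigonometric polynomial with constant term $1$ and degree less than $g_k$. The function $\Phi_k(g_k\xi)$ has nonzero Fourier coefficients only at multiples of $g_k$. Therefore (10) gives
$$\int_{\|\xi\|\ge2^{-k}}|R_{j,k+1}-R_{j,k}|\,d\xi\le\int_{\mathbb T}R_{j,k}(\xi)\,\Phi_k(g_k\xi)\,d\xi=\int_{\mathbb T}\Phi_k\le2^{-k}.$$
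Thus $R_{j,k}\to R_j$ in $L^1$ on every compact subset of $\mathbb T\setminus\{0\}$. It follows that $\sigma_j$ agrees with $R_j\,d\xi$ on $\mathbb T\setminus\{0\}$.

The maximal spectral type is therefore equivalent to Lebesgue measure, apart from an atom at $0$. By ergodicity, that atom corresponds exactly to the constant functions. Since the spectrum is simple, the theorem follows. ∎
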